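\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[ruled]{algorithm}
\usepackage{algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\MMS}{\mathrm{MMS}}
\title{Maximin Share Allocation:\\Four Fifths from Private Greedy Schedules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the division of indivisible goods among $n$ agents with nonnegative additive valuations. We prove that some allocation gives every agent at least $4/5$ of her maximin share (MMS), and that a $(4/5-\varepsilon)$-MMS allocation can be found in time polynomial in the input size and $1/\varepsilon$. The best previous factor valid for every $n$ was $7/9$. Our main tool is the reverse sweep that Chen introduced for temporal fair division, which we use to turn $n$ unrelated greedy schedules into one allocation. The same tool gives a lottery that is exactly proportional ex ante and $(3n-1)/(4n-2)$-MMS ex post, improving the factor $1/2$. It also gives a feasible, self-maximizing, polynomial-time share that is at least $(3n-1)/(4n-2)$ times the MMS, improving the factor $2n/(3n-1)$.
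\end{abstract}

\section{Introduction}
When goods are indivisible, an agent cannot always be given a $1/n$ fraction of their total value. The maximin share of Budish~\cite{Budish} is the standard replacement. It is the largest value $\mu$ such that the agent can split the goods into $n$ bundles, each worth at least $\mu$ to her.

Even this share cannot always be given to all agents at once~\cite{KPW}. Determining the fraction that can be guaranteed for additive valuations is a central problem of fair division. The known factor has risen from $2/3$~\cite{KPW} to $3/4$~\cite{Ghodsi}, and then in small steps to $7/9$~\cite{GargTaki,AkramiGarg,Heidari,HuangZhou}.

The difficulty is that agents disagree about which partitions are good. A recent result on a different question offers a way to reconcile them. Chen~\cite{Chen} studies items that arrive in a known order, and seeks an allocation that is fair after each arrival. Each agent processes the items on her own, and a sweep in reverse order then chooses the recipients. We observe that the process run by an agent is Graham's list scheduling. The sweep therefore proves the following: for any ordering of the agents, some allocation gives the $r$th agent at least the $r$th largest load of \emph{her own} schedule. What does this principle say about maximin shares in the classical setting, where we may choose the order of the items?

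\subsection{Three main results}
The notions used below are defined in Section~\ref{sec:model}.

\begin{enumerate}[leftmargin=*,itemsep=0.6em]
\item \textbf{Allocations: four fifths of the maximin share.}
Every additive goods instance has a $4/5$-MMS allocation, and a $(4/5-\varepsilon)$-MMS allocation can be computed in time polynomial in the input size and $1/\varepsilon$ (Theorem~\ref{thm:main}).

\item \textbf{Lotteries: three quarters with exact proportionality.}
A uniform lottery over $n$ allocations, computable in polynomial time, is proportional ex ante and $(3n-1)/(4n-2)$-MMS ex post (Theorem~\ref{thm:lottery}). For chores, the corresponding factor is $4/3-1/(3n)$.

\item \textbf{Shares: three quarters with an incentive to report truthfully.}
Babaioff and Feige~\cite{BF} ask how well the MMS can be approximated by a share that is feasible, self-maximizing, and computable in polynomial time. We show that the factor $(3n-1)/(4n-2)$ is attainable (Theorem~\ref{thm:share}).
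\end{enumerate}

The first result takes most of the paper. The other two follow quickly from the principle above and classical scheduling bounds. Table~\ref{tab:results} compares them with earlier work. We do not claim that any of these factors is optimal.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}lll@{}}
\toprule
Requirement & Previous factor & This paper\\
\midrule
One allocation$^{*\dagger}$ & $7/9$~\cite{HuangZhou} & $\boldsymbol{4/5}$\\
Ex-ante proportional lottery & $1/2$~\cite{BEF} & $\boldsymbol{(3n-1)/(4n-2)}$\\
Self-maximizing polynomial-time share$^{*}$ & $2n/(3n-1)$~\cite{BF} & $\boldsymbol{(3n-1)/(4n-2)}$\\
\bottomrule
\end{tabular}
\caption{Fractions of the MMS guaranteed for additive goods and every number of agents.}
\label{tab:results}
\begin{minipage}{0.92\linewidth}\footnotesize
$^{*}$ The factor $4/5$ was known for $n\le4$~\cite{Ghodsi,BF}.\\
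$^{\dagger}$ Factors tending to one are known for sufficiently large $n$~\cite{Lin}.
\end{minipage}
\end{table}

\subsection{Proof overview}
Scale every MMS to one. We may assume that all agents rank the goods in the same order.

\paragraph{Private schedules.}
After some standard reductions, each agent starts from the bags $\{k,2n+1-k\}$ and adds every further good to the bag she values least. Suppose that $f_i$ of agent $i$'s bags end below $4/5$. We do not need every $f_i$ to vanish, because agents with large $f_i$ can be placed early in the ordering. The sweep finishes the allocation unless, for some $j$, all but $j-1$ agents have $f_i\ge j$.

\paragraph{Many short bags give many pairs.}
In that case we find $j$ disjoint pairs of goods. Each is worth at least $4/5$ to one of these agents and at most one to all of them. Removing a pair worth at most one, together with one agent, does not push an MMS below one. Only the $j-1$ exceptional agents can object, and they are outnumbered by the pairs. A matching argument then hands out some of the pairs so that no objector remains, and the algorithm repeats.

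\paragraph{Weights.}
We obtain the pairs by comparing an agent's schedule with her MMS partition under three weight functions. The first shows that $f$ short bags force more than $3f$ bags of value above one. The other two show that the agent has many goods in specific value ranges. One of our reductions can lower an MMS, but it preserves all three weighted versions of it.

\subsection{Related work}
\paragraph{Approximate maximin shares.}
After the factor $3/4$ of Ghodsi et al.~\cite{Ghodsi}, Garg and Taki~\cite{GargTaki} obtained $3/4+1/(12n)$, Akrami and Garg~\cite{AkramiGarg} obtained $3/4+3/3836$, Heidari et al.~\cite{Heidari} obtained $10/13$, and Huang and Zhou~\cite{HuangZhou} obtained $7/9$. No factor above $39/40$ is possible~\cite{FST}; see~\cite{EG} for further impossibility bounds. Lin et al.~\cite{Lin} show that the optimal factor tends to one as $n$ grows. Feige and Grinberg~\cite{FG1,FG2} also study large $n$, and prove that a loss of $\Omega(1/\log n)$ is unavoidable.

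\paragraph{Borrowed techniques.}
Lemma~\ref{lem:rank} is a reformulation of Chen's construction~\cite{Chen}. Our initial bags and first two reductions follow~\cite{GargTaki,AkramiGarg}. Moving a reduction to the least valuable goods that suffice is used in~\cite{Heidari,HuangZhou}, and lowering an agent's target after a failure is used in~\cite{GargTaki,HuangZhou}. Our weight functions are in the spirit of the calibration functions of~\cite{Heidari} and of dual feasible functions in bin packing~\cite{FS}. The matching step is the alternating-path argument for envy-free matchings~\cite{AS}. What we add is the use of private schedules as the last step, and the link between short bags and removable pairs.

\paragraph{Lotteries and shares.}
Babaioff, Ezra, and Feige~\cite{BEF} combine ex-ante proportionality with half of the truncated proportional share, which is at least the MMS. Babaioff and Frosh~\cite{Frosh} obtain stronger guarantees for few agents. Akrami et al.~\cite{AGST} give MMS guarantees that depend on a priority rank, and randomize the ranks to obtain a fraction of the MMS ex ante. We randomize in the same way, but our rank guarantees average to the full proportional share.

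\section{Model and preliminaries}\label{sec:model}
There are $n$ agents and a set $M$ of $m$ items. Agent $i$ has an additive valuation $v_i$. The items are goods, with nonnegative values, unless we say otherwise. Chores have nonnegative additive costs $c_i=-v_i$. In statements about running time, values are rational. We write $[n]=\{1,\dots,n\}$ and $y_+=\max\{y,0\}$.

\begin{definition}[Maximin share]
For goods, $\MMS_i$ is the maximum of $\min_k v_i(P_k)$ over partitions $(P_1,\dots,P_n)$ of $M$. An allocation $(A_1,\dots,A_n)$ is $\alpha$-MMS if $v_i(A_i)\ge\alpha\,\MMS_i$ for all $i$. For chores, $\MMS_i$ is the minimum of $\max_k c_i(P_k)$, and the requirement is $c_i(A_i)\le\alpha\,\MMS_i$.
\end{definition}

\begin{definition}[Lotteries]
A distribution over allocations is \emph{proportional ex ante} if $\mathbb E[v_i(A_i)]\ge v_i(M)/n$ for all $i$. It is \emph{$\alpha$-MMS ex post} if every allocation in its support is $\alpha$-MMS.
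\end{definition}

\begin{definition}[Shares~\cite{BF}]
For fixed $n$, a \emph{share} assigns to each valuation $v$ a number $s(v)\le v(M)$ that does not depend on the names of the goods. A bundle $S$ is \emph{acceptable} for $v$ if $v(S)\ge s(v)$. The share is \emph{feasible} if every instance has an allocation in which each agent's bundle is acceptable for her. It is \emph{self-maximizing} if, for all $v$ and $v'$, the least $v$-value of a bundle acceptable for $v'$ is at most the least $v$-value of a bundle acceptable for $v$.
\end{definition}

An instance is \emph{ordered} if $M=[m]$ and $v_i(1)\ge\dots\ge v_i(m)$ for every $i$. The following reduction is due to Bouveret and Lema\^itre~\cite{BL}.

\begin{lemma}[Ordering]\label{lem:order}
Sort each agent's values to obtain an ordered instance. Any allocation of that instance can be converted in polynomial time into an allocation of the original instance in which no agent's value is smaller.
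\end{lemma}
\begin{proof}
For $c=1,\dots,m$, let the owner of item $c$ pick her favorite remaining original item. Only $c-1$ items are gone, so she gets at least her $c$th largest value.
\end{proof}

The \emph{longest processing time} rule (LPT) starts from $n$ empty bags. It takes nonnegative numbers in nonincreasing order and adds each to a bag of least load.

\begin{theorem}[LPT bounds~\cite{CKW,Graham}]\label{thm:lpt}
The least load of LPT is at least $(3n-1)/(4n-2)$ times the least load of any partition into $n$ bags. The greatest load of LPT is at most $4/3-1/(3n)$ times the greatest load of any such partition.
\end{theorem}

\section{From private schedules to one allocation}\label{sec:rank}
\subsection{Preprocessing: private schedules}
Fix $n$ disjoint initial bags, possibly empty, and list the other items as $g_1,\dots,g_h$. In the \emph{private schedule} of agent $i$, each good $g_t$ in turn is added to a bag of least $v_i$-value. For chores, each is added to a bag of greatest $v_i$-value, that is, of least cost. The \emph{load} of a bag is its value. Let
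\[
L_i^t(1)\ge\dots\ge L_i^t(n)
\]
be the loads after $t$ steps. Different agents generally end with different partitions.

\paragraph{A schedule example.}
Take three empty bags and five goods, with value rows $(5,4,3,3,2)$, $(9,2,2,2,2)$, and $(3,3,3,3,3)$. The final loads are $(6,6,5)$, $(9,4,4)$, and $(6,6,3)$. If the agents are ranked in the order $3,1,2$, the next lemma promises them $6$, $6$, and $4$. The bundles $\{g_3,g_4\}$, $\{g_2,g_5\}$, and $\{g_1\}$ meet these promises.

\subsection{The reverse sweep}
\begin{lemma}[Ranked allocation]\label{lem:rank}
For every bijection $\rho$ from the agents to $[n]$, there is an allocation of all items with $v_i(A_i)\ge L_i^h(\rho(i))$ for every $i$. It can be found in polynomial time.
\end{lemma}
\begin{proof}
We use induction on $h$. If $h=0$, let the agents pick their favorite remaining bags in the order $\rho$. The agent of rank $r$ gets one of her $r$ best bags.

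If $h>0$, create $n$ slots. Let $k^*=n$ for goods and $k^*=1$ for chores. Agent $i$ values slot $k\ne k^*$ at $L_i^{h-1}(k)$, and slot $k^*$ at $L_i^{h-1}(k^*)+v_i(g_h)$. These values are a rearrangement of her loads after $h$ steps. Let the agents pick their favorite remaining slots in the order $\rho$, and let $\rho'(i)$ be the slot picked by $i$. She values it at least $L_i^h(\rho(i))$. Apply the induction hypothesis to the bijection $\rho'$, and give $g_h$ to the agent who picked slot $k^*$. Every agent receives at least the value of her slot.
\end{proof}

For goods, the loads above are the quantities $D_i(t)+b_{i,g}(t)$ of Chen's budget process, with the initial bags treated as its first $n$ goods. The lemma then also follows from~\cite[Lemma~3.2]{Chen}, by letting the agents choose their first representatives in the order $\rho$.

\section{Allocations: four fifths of the maximin share}\label{sec:main}
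We work with an ordered instance, padded with worthless goods so that $m\ge4n$. Each agent has a positive target, and her valuation is scaled so that the target is one. She is \emph{sound} if the goods of this input can be split into $n$ bundles, each worth at least one to her. The algorithm either gives every agent value at least $4/5$, or names an agent who is not sound.

\subsection{The allocation algorithm and its complexity}
An agent who receives a bundle leaves with it. From now on, $n$ and $m$ count the remaining agents and goods, and the remaining goods are renumbered $1,\dots,m$ in their original order. Before the last step, no agent leaves with more than four goods, so $m\ge4n$ always holds. Define the \emph{windows}
\[
W_k=\{kn-k+1,\dots,kn+1\}\qquad(k=0,1,2,3).
\]
The private schedules start from the bags $\{k,2n+1-k\}$, $k\in[n]$, and place the goods $2n+1,\dots,m$ in this order. A bag is \emph{short} if its final load is below $4/5$. Let $f_i$ be the number of short bags of agent $i$.

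\begin{definition}[Regular agents]\label{def:regular}
An agent with values $x_1\ge\dots\ge x_m$ and $f\ge1$ short bags is \emph{regular} if the following hold.
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item $x_1<3/5$.
\item For every good $r$ with $x_r>1/2$, at least $f$ goods have values in $[4/5-x_r,\,1-x_r]$.
\item Either $x_{3f}>2/5$, or both $x_{4f}>11/30$ and $e+e'/2\ge f$. Here $e$ goods have value at least $13/30$, and $e'$ goods have value in $(2/5,13/30)$.
\end{enumerate}
\end{definition}

For a set $Y$ of agents, a pair $P$ of goods is \emph{$Y$-admissible} if $4/5\le\max_{i\in Y}v_i(P)\le1$.

\begin{algorithm}[H]
\caption{Allocation with unit targets}\label{alg:main}
\begin{algorithmic}[1]
\Require An ordered instance with $m\ge4n$.
\Ensure Disjoint bundles worth at least $4/5$ to their owners, or an agent who is not sound.
\While{some agent remains}
 \If{$v_i(W_k)\ge4/5$ for some agent $i$ and some $k\in\{0,1,2,3\}$}
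  \State Give $W_k$ to $i$
 \ElsIf{$v_i(\{1,c\})\ge4/5$ for some agent $i$ and some $c\ge2n+1$}
  \State Choose such $i$ and $c$ with $c$ largest, and give $\{1,c\}$ to $i$\label{line:top}
 \Else
  \State Compute the private schedules and renumber the agents so that $f_1\ge\dots\ge f_n$\label{line:schedule}
  \State \textbf{if} some agent $i$ with $f_i\ge1$ is not regular \textbf{then} name $i$ and stop
  \State \textbf{if} $f_r\le n-r$ for all $r$ \textbf{then} apply Lemma~\ref{lem:rank} with $\rho(r)=r$ and stop\label{line:sweep}
  \State Choose $r$ with $f_r>n-r$, and put $Y=[r]$ and $j=n-r+1$
  \State Find $j$ disjoint $Y$-admissible pairs\label{line:find}
  \State Hand out some of these pairs by Lemma~\ref{lem:handout}\label{line:handout}
 \EndIf
\EndWhile
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Handing out pairs]\label{lem:handout}
Suppose there are $j$ disjoint $Y$-admissible pairs and $j-1$ agents outside $Y$. In polynomial time, one or more of the pairs can be given to distinct agents so that each recipient gets value at least $4/5$, and every other agent values each of the given pairs at most one.
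\end{lemma}
\begin{proof}
Join each agent outside $Y$ to the pairs that she values above one, and take a maximum matching. Some pair $P_0$ is unmatched. Let $\mathcal S$ consist of $P_0$ and the pairs reachable from it by alternating paths. Every pair in $\mathcal S\setminus\{P_0\}$ is matched. There is no augmenting path, so every agent adjacent to $\mathcal S$ is matched to a pair of $\mathcal S$. Give these pairs to their partners, and give $P_0$ to an agent of $Y$ who values it at least $4/5$. The remaining agents outside $Y$ are not adjacent to $\mathcal S$, and those in $Y$ value every pair at most one.
\end{proof}

\paragraph{Time complexity.}
Each round stops or removes an agent. It computes at most $n$ schedules and two maximum matchings, one of them in the graph of admissible pairs. The algorithm therefore runs in polynomial time. It remains to prove that a named agent is not sound, and that line~\ref{line:find} succeeds.

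\subsection{Weights that survive the reductions}\label{sec:weights}
In this subsection and the next, fix a round that reaches line~\ref{line:schedule} and a remaining sound agent with $f\ge1$ short bags. All values and loads are hers. Write $x_1\ge\dots\ge x_m$ for the remaining values, and put $z=x_{2n+1}$. Since neither of the first two rules applies,
\begin{equation}\label{eq:irr}
x_{n+1}<\tfrac25,\qquad z<\tfrac4{15},\qquad x_{3n+1}<\tfrac15,\qquad x_1+z<\tfrac45.
\end{equation}
The least load never decreases and ends below $4/5$. Hence \emph{every good $c>2n$ is placed on a load below $4/5$}.

Call a pair removed in an earlier round by line~\ref{line:top} \emph{costly} if its values $a\ge a'$ satisfy $a+a'>1$. The agent valued both $W_0$ and $W_2$ below $4/5$ in that round, so
\begin{equation}\label{eq:costly}
\tfrac{11}{15}<a<\tfrac45,\qquad \tfrac15<a'<\tfrac4{15}.
\end{equation}
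Costly pairs may push her MMS below one. We therefore track weights in place of values.

\begin{lemma}[Surviving weights]\label{lem:weights}
Let $w:[0,\infty)\to[0,\infty)$ be nondecreasing, and let $C>0$. Suppose that
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\sum_k w(y_k)\ge C$ for every finite family with $\sum_k y_k\ge1$;
\item $w(a)+w(a')\le C$ whenever $a+a'\le1$ or $a,a'$ are the values of a costly pair.
\end{enumerate}
Give a good of value $x$ the weight $w(x)$. Then the remaining goods can be split into $n$ parts, each of weight at least $C$.
\end{lemma}
\begin{proof}
Initially this follows from soundness and (i). We check that each removal preserves it. Goods left over from a dissolved part are added to any other part.

Suppose $W_k$ is removed. Some part $P$ contains at least $k+1$ of the first $kn+1$ goods. Since $W_k$ consists of the last $k+1$ of these goods, $P$ contains at least $|W_k\setminus P|$ goods that precede $W_k$. Use them to replace the goods of $W_k$ in the other parts, and dissolve $P$.

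Every other removed bundle is a pair of weight at most $C$, by (ii) and Lemma~\ref{lem:handout}. If it lies in one part, dissolve that part. Otherwise merge what is left of the two parts that meet it. The merged part has weight at least $2C-C=C$.
\end{proof}

\begin{lemma}[Two counting inequalities]\label{lem:count}
For $\eta\in[1/10,2/15]$, let $r_\eta(x)=\min\{(x-2/5+\eta)_+,\eta\}$. Then
\begin{align}
\sum_{c=1}^m\Bigl(\min\{x_c,\tfrac15\}+(x_c-\tfrac25)_+\Bigr)&\ge\tfrac35\,n,\label{eq:three}\\
\sum_{c=1}^m\Bigl(\min\{x_c,\eta\}+r_\eta(x_c)\Bigr)&\ge4\eta n,\label{eq:four}
\end{align}
provided that $x_1<3/5$.
\end{lemma}
\begin{proof}
Let $R$ be one of the two sets
\[
[0,\tfrac15]\cup[\tfrac25,\tfrac35]\cup[\tfrac45,1],
\qquad
[0,\eta]\cup[\tfrac25-\eta,\tfrac25]\cup[\tfrac35,\tfrac35+\eta]\cup[1-\eta,1].
\]
Put $w(x)=|R\cap[0,x]|$ and $C=|R|$, where $|\cdot|$ denotes length. For $x<3/5$, these weights are the summands in \eqref{eq:three} and \eqref{eq:four}. It suffices to check the hypotheses of Lemma~\ref{lem:weights}.

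The components of $R$ have a common length $d$. The gaps between them have lengths $(\frac15,\frac15)$ or $(\frac25-2\eta,\frac15,\frac25-2\eta)$. Let $G_k$ be the total length of the first $k$ gaps. Since $\eta\ge1/10$, any $k$ consecutive gaps have total length at least $G_k$. If an interval $I$ has $|R\cap I|=y\in(kd,(k+1)d]$, then it meets at least $k+1$ components. Thus $|I|\ge y+G_k$, and $w(|I|)\ge w(y+G_k)=y$. It follows that $w$ is subadditive. As $w(1)=C$, this gives (i).

The set $R$ is symmetric about $1/2$, so $w(a)+w(1-a)=C$ for $a\in[0,1]$. Also $w(4/5)+w(4/15)=C$ in both cases. With \eqref{eq:costly} and monotonicity, this gives (ii).
\end{proof}

The third weight function replaces the statement that the remaining goods have total value at least $n$. A costly pair shows that the agent's small goods are very small, and we compensate her by giving them extra weight.

\begin{lemma}[Adjusted values]\label{lem:adjust}
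There are a nondecreasing weight function $\varphi$ and a number $\lambda\in[1,4/3]$ such that the remaining goods can be split into $n$ parts of weight at least one, and:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\varphi(x_c)\le\lambda x_c$ for all $c$, and $\varphi(x_c)\le x_c$ if $c\le2n$ or $x_c\ge1/5$;
\item a bag of final load at most one has weight at most one, and a short bag has weight below one;
\item if $z\le1/5$, then $\varphi(x_1)\le1-\lambda(1/5+z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If there is no costly pair, take $\varphi(x)=x$ and $\lambda=1$, and use Lemma~\ref{lem:weights} and \eqref{eq:irr}. Otherwise, let $4/5-\xi$ be the largest $a$ and $\sigma$ the largest $a'$ over the costly pairs $(a,a')$. Then $0<\xi<1/15$ and $1/5+\xi<\sigma<4/15$. Put $\lambda=\sigma/(1/5+\xi)\in(1,4/3)$, and define
\[
\varphi(x)=\max\{x,\min\{\lambda x,\sigma\}\}\quad(0\le x\le\tfrac12),\qquad
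\varphi(x)=1-\varphi(1-x)\quad(\tfrac12<x\le1),
\]
with $\varphi(x)=1$ for $x>1$. This function is nondecreasing.

We check the hypotheses of Lemma~\ref{lem:weights} with $C=1$. Condition (i) is immediate if some number is at least one. It also holds if all numbers are at most $1-\sigma$, where $\varphi(y)\ge y$. Suppose one number is $x\in(1-\sigma,1)$. The others sum to at least $1-x$, and each satisfies $\varphi(y)\ge\min\{\lambda y,\sigma\}$. Their total weight is therefore at least $\min\{\lambda(1-x),\sigma\}=\varphi(1-x)$, which gives (i). Condition (ii) follows from the symmetry of $\varphi$, together with $\varphi(4/5-\xi)=1-\sigma$ and $\varphi(\sigma)=\sigma$.

Next we locate the remaining values. When a costly pair $(a,a')$ is removed, the choice of the largest $c$ in line~\ref{line:top} means that no good has value in $[4/5-a,a')$. These intervals all contain $[1/15,1/5]$, so no remaining good has value in $[\xi,\sigma)$. When the pair with $a'=\sigma$ was removed, the first $2n$ goods had value at least $\sigma$. This stays true, since each departing agent takes at most two of the first $2n$ goods.

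We have $\varphi(x)=\lambda x$ for $x<\xi$ and $\varphi(x)\le x$ for $x\ge\sigma$. This proves (a), and it proves (b) for a bag with no good below $\xi$. A bag that has such a good receives one of them last, so its final load is below $4/5+\xi$. Its first good has value above $1/5$ and weight at most its value. The bag's weight is thus at most
\[
\tfrac15+\lambda(\tfrac35+\xi)\le\tfrac15+3\sigma<1.
\]
Finally, if $z\le1/5$, then $z<\xi$. Since $x_1\le4/5-\xi$, we get $\varphi(x_1)\le1-\sigma\le1-\lambda(1/5+z)$.
\end{proof}

\subsection{Structural properties of a schedule with short bags}
We now show that the agent fixed in Section~\ref{sec:weights} is regular.

\begin{lemma}[The first placed good is large]\label{lem:large}
We have $z>1/5$. Consequently, (P1) holds.
\end{lemma}
\begin{proof}
Suppose $z\le1/5$. Lower the weights of Lemma~\ref{lem:adjust} until each part has weight exactly one, and list the resulting numbers as $u_1\ge\dots\ge u_m\ge0$. Then $u_c\le\varphi(x_c)$ for every $c$, and $[m]$ can be split into $n$ parts of $u$-sum one. For $k\in[n]$, put
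\[
B_k=x_k+x_{2n+1-k},\qquad U_k=u_k+u_{2n+1-k}\le B_k.
\]
Let $\tau_k$ be the sum of $u_c$ over the goods $c>2n$ in bag $k$, and let $\tau=\sum_k\tau_k$. Then $\sum_k(U_k+\tau_k)=n$. The set $K=\{k:B_k<4/5\}$ contains the short bags. Bags outside $K$ receive no further goods, and bags in $K$ end below $4/5+z\le1$.

If every $U_k\le1$, then Lemma~\ref{lem:adjust}(b) gives $U_k+\tau_k\le1$ for all $k$, strictly for a short bag. This is impossible. So let $p$ be the largest index with $U_p>1$, and put
\[
b=u_{2n+1-p},\qquad \gamma=\lambda(\tfrac15+z).
\]
By Lemma~\ref{lem:adjust}(c), $1-u_k\ge\gamma$ for all $k$. In particular, $b>\gamma$.

None of the indices $1,\dots,p$ shares a part with another index at most $2n+1-p$. The $2(n-p)+1$ indices $p+1,\dots,2n+1-p$ therefore lie in $n-p$ parts. Three of them share a part, so $b\le1/3$. It follows that $U_k\ge2b$ for all $k$: for $k>p$ both terms are at least $b$, and for $k\le p$ we have $u_k>1-b\ge2b$.

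We claim that
\begin{equation}\label{eq:excess}
\sum_k(U_k-1)_+\le(b-\gamma)\,\tau/\gamma.
\end{equation}
The term $(U_k-1)_+$ is the length of the interval $[1-u_k,u_{2n+1-k})$, which is empty or contained in $[\gamma,b)$. Fix $\theta\in[\gamma,b)$. The indices $k\in[n]$ with $u_k\ge1-\theta$ form an initial segment, say of size $N$. Those with $u_{2n+1-k}\le\theta$ form an initial segment of size $N'$. So $\theta$ lies in $(N-N')_+$ of the intervals. The indices $1,\dots,N$ lie in different parts, and all other members $c$ of these parts have $u_c\le\theta$. Since $u_n\ge b>\theta$, only $N'$ indices $c\le2n$ have $u_c\le\theta$. Hence at least $N-N'$ of these parts consist of one index $k\le N$ and indices above $2n$. Each such part contributes $1-u_k\ge\gamma$ to $\tau$. Thus $(N-N')_+\le\tau/\gamma$, and integrating over $\theta$ gives \eqref{eq:excess}.

By \eqref{eq:excess},
\begin{equation}\label{eq:total}
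n=\sum_kU_k+\tau\le(n-|K|)+\sum_{k\in K}\Bigl(B_k+\frac b\gamma\,\tau_k\Bigr).
\end{equation}
For $k\in K$, we have $\tau_k\le\lambda(4/5+z-B_k)$. Using $B_k\ge2b$ and $b>1/5+z$, we obtain
\[
B_k+\frac b\gamma\,\tau_k\le B_k+\frac{b\,(4/5+z-B_k)}{1/5+z}\le2b+\frac{b\,(4/5+z-2b)}{1/5+z}<1.
\]
The last inequality holds because
\[
(\tfrac15+z)(1-2b)-b(\tfrac45+z-2b)=z(1-3b)+2(b-\tfrac3{10})^2+\tfrac1{50}>0.
\]
As $K$ is nonempty, this contradicts \eqref{eq:total}. Hence $z>1/5$, and \eqref{eq:irr} gives $x_1<3/5$.
\end{proof}

\paragraph{The last overflow.}
Call a bag \emph{overfull} if its final load exceeds one. By Lemma~\ref{lem:adjust}(b), some bag is overfull. All initial loads are below $3/5+2/5$, so there is a last good $t>2n$ whose placement raises a load above one. Put $s=x_t$. Then $1/5<s\le z$, and $t\le3n$ by \eqref{eq:irr}.

Let $T\ge t$ be largest such that each of the goods $t+1,\dots,T$ raises the load of its bag to at least $4/5$. Call the goods $1,\dots,T$ \emph{early} and the others \emph{late}. Let $F=4/5-\delta$ be the least load once the early goods are placed. Every early good $c>2n$ is placed on a load at most $F$. In particular $F+s>1$, so
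\begin{equation}\label{eq:delta}
0<\delta<s-\tfrac15<\tfrac1{15}.
\end{equation}
By the choice of $T$, each late good has value below $\delta$. Every bag is of exactly one of the following types.
\begin{itemize}[leftmargin=*]
\item \emph{Type A.} Its initial load is at least $4/5$. It receives no further good.
\item \emph{Type B.} It reaches $4/5$ when an early good $c>2n$ is placed, and receives nothing afterwards. Its goods other than $c$ form its \emph{base}, of value $\beta\le F$.
\item \emph{Type C.} Its early goods have total value $\beta\in[F,4/5)$, and they form its \emph{base}. Its late goods have total value below $(4/5-\beta)+\delta$, and below $4/5-\beta$ if the bag is short.
\end{itemize}
Short bags have type C. Overfull bags have type B and contain only goods of index at most $t$. A base contains the two initial goods of its bag, and none of $t+1,\dots,T$. Its goods therefore have value at least $s>1/5$, so a base has two or three goods.

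\begin{lemma}[Many overfull bags]\label{lem:over}
More than $3f$ bags are overfull.
\end{lemma}
\begin{proof}
Use the weights of Lemma~\ref{lem:adjust}, which sum to at least $n$. An overfull bag has weight at most its load, which is below $F+4/15=1+(1/15-\delta)$. A short bag has weight at most
\[
\beta+\lambda(\tfrac45-\beta)\le\tfrac45+\tfrac\delta3<1-3(\tfrac1{15}-\delta).
\]
Every other bag has weight at most one.
\end{proof}

\begin{lemma}[Goods of intermediate value]\label{lem:middle}
Property (P2) holds.
\end{lemma}
\begin{proof}
Let $\eta=\max\{1/10,2\delta\}<2/15$ and $J=(2/5-\eta,2/5)$. Call a bag \emph{marked} if one of its two initial goods has value in $J$. We first show that at least $f$ bags are marked.

Use the weights $\min\{x,\eta\}+r_\eta(x)$ of \eqref{eq:four}. The term $r_\eta$ vanishes on all goods $c>2n$, since $z<4/15<2/5-\eta$. We claim that a base of value $\beta$ has weight at most
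\begin{equation}\label{eq:base}
3\eta\quad\text{if its bag is unmarked},\qquad
3\eta+\bigl(\eta-(\tfrac45-\beta)\bigr)_+\quad\text{if it is marked}.
\end{equation}
Let $y\ge y'$ be the values of the two initial goods.
\begin{itemize}[leftmargin=*]
\item Suppose the base has two goods. If $r_\eta(y')=0$, its weight is at most $3\eta$. Otherwise $y'\in J$, because $y'<2/5$. The bag is then marked, and the weight is at most $2\eta+\beta-2(2/5-\eta)=4\eta-(4/5-\beta)$.
\item Suppose the base has three goods. Then $y<\beta-2/5<2/5$ and $y+y'<\beta-1/5$. The weight is $3\eta+r_\eta(y)+r_\eta(y')$, and both $r_\eta$ terms vanish if the bag is unmarked. If only the first is positive, it is below $\eta-(4/5-\beta)$. If both are positive, their sum is below $\beta-1+2\eta<\eta-(4/5-\beta)$.
\end{itemize}
This proves \eqref{eq:base}.

Put $D=\eta-\delta\ge\delta$. A bag of type A has weight at most $4\eta$. In a bag of type B, we have $4/5-\beta\ge\delta$, and the last good has weight at most $\eta$. In a bag of type C, we have $4/5-\beta\le\delta$, and the late goods have weight at most their value. So \eqref{eq:base} gives the following upper bounds on the weight of a whole bag.
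\[
\begin{array}{l|cc}
 &\text{unmarked}&\text{marked}\\ \hline
\text{type B}&4\eta&4\eta+D\\
\text{type C, not short}&3\eta+2\delta\le4\eta&4\eta+\delta\le4\eta+D\\
\text{short}&3\eta+\delta=4\eta-D&4\eta
\end{array}
\]
The total weight is thus at most $4\eta n-Df$, plus $D$ for each marked bag. By \eqref{eq:four}, at least $f$ bags are marked. Hence at least $f$ goods have values in $J$.

Now let $x=x_r\in(1/2,3/5)$. If $x\ge2/5+\eta$, then $J\subseteq[4/5-x,1-x]$ and we are done. Otherwise $\eta>1/10$. Then $\eta=2\delta$, $F<3/4$, $s>1/4$, and $1-x>3/5-2\delta$. The base of an overfull bag has value at most $F<3s$, so it has two goods $y\ge y'$. We have $y+y'>1-z>11/15$, and hence $y>11/30>4/5-x$. By \eqref{eq:delta}, also $y\le F-s<3/5-2\delta<1-x$. Lemma~\ref{lem:over} now gives more than $f$ goods in the required range.
\end{proof}

\begin{lemma}[Goods of large value]\label{lem:top}
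Property (P3) holds.
\end{lemma}
\begin{proof}
\emph{Case 1: some base has three goods.} Let it belong to bag $k$, whose initial values are $y\ge y'\ge z$. Then $y+y'<3/5$, so $y<3/5-z$ and $y'<3/10$. Call a bag \emph{heavy} if its initial load exceeds $1-z$. A bag of index at least $k$ has initial load at most $2y<6/5-2z<1-z$, so it is not heavy. The second initial good of a heavy bag therefore has value at most $y'$. Its first has value above $1-z-3/10>2/5$.

It suffices to find $3f$ heavy bags. Consider the moment just after good $t$ is placed, when every overfull bag is complete. A bag with two goods is heavy, because $t$ was placed on a least load and that load exceeded $1-s\ge1-z$. An overfull bag with three goods is also heavy. Since $t\le3n$, there are at least as many bags with two goods as with four or more. So the heavy bags are at least as numerous as the overfull ones, and Lemma~\ref{lem:over} gives $x_{3f}>2/5$.

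\emph{Case 2: every base has two goods.} Overfull bags have initial load above $1-z>11/15$, and short bags have initial load at least $F>11/15$. There are more than $4f$ such bags in all, so $x_{4f}>11/30$.

The sum of $\min\{x_c,1/5\}$ over any bag is at most $3/5$, because $2\delta<1/5$. Over a short bag it is at most $2/5+\delta$. By \eqref{eq:three},
\[
\sum_c(x_c-\tfrac25)_+\ge f(\tfrac15-\delta).
\]
Every term is below $1/5-\delta$, since $x_1<4/5-s<3/5-\delta$. A term with $x_c<13/30$ is below $1/30<(1/5-\delta)/2$. Therefore $e+e'/2\ge f$.
\end{proof}

\subsection{The approximation guarantee}
Regularity concerns one agent at a time. The next lemma derives from it pairs that suit all agents of $Y$ simultaneously.

\begin{lemma}[Admissible pairs]\label{lem:pairs}
Let $Y$ be a nonempty set of regular agents, each with $f_i\ge j\ge1$. Then there are $j$ disjoint $Y$-admissible pairs.
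\end{lemma}
\begin{proof}
\emph{Case 1: some agent of $Y$ values good $j+1$ above $1/2$.} Fix $r\in[j]$. Let $c\ge j+1$ be largest such that some $i\in Y$ has $v_i(r)+v_i(c)>1$, and take such an $i$. Then $v_i(r)>1/2$. By (P2), there are at least $j$ goods $c'$ with $4/5\le v_i(r)+v_i(c')\le1$. Each has $c'>c$, so $\{r,c'\}$ is $Y$-admissible by the choice of $c$. Every $r\in[j]$ thus has at least $j$ possible partners outside $[j]$, and distinct partners can be chosen greedily.

\emph{Case 2: Case 1 fails, and some agent of $Y$ values good $3j$ above $2/5$.} Any two of the goods $j+1,\dots,3j$ form a $Y$-admissible pair.

\emph{Case 3: every agent of $Y$ values good $3j$ at most $2/5$.} Choose $i\in Y$ with the largest number of goods of value above $1/2$. She satisfies the second alternative of (P3), so $v_i(4j)>11/30$ and $e+\lfloor e'/2\rfloor\ge j$. The goods counted by $e$ and $e'$ have indices below $3j$.

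A good counted by $e$, together with any of $3j+1,\dots,4j$, is worth more than $13/30+11/30=4/5$ to $i$. By (P1), this pair is worth at most $3/5+2/5$ to every agent of $Y$. By the choice of $i$, a good counted by $e'$ is worth at most $1/2$ to every agent of $Y$. Any two such goods therefore form a $Y$-admissible pair. This gives $\min\{e,j\}+\lfloor e'/2\rfloor\ge j$ disjoint pairs.
\end{proof}

\begin{theorem}[Four fifths of the maximin share]\label{thm:main}
Every instance with nonnegative additive valuations has a $4/5$-MMS allocation. For every $\varepsilon\in(0,4/5)$, a $(4/5-\varepsilon)$-MMS allocation can be computed in time polynomial in the input size and $1/\varepsilon$.
\end{theorem}
\begin{proof}
We first verify Algorithm~\ref{alg:main}. By Lemmas~\ref{lem:large}, \ref{lem:middle}, and~\ref{lem:top}, a sound agent with a short bag is regular. Hence a named agent is not sound. At line~\ref{line:find}, all agents of $Y$ are regular and have $f_i\ge j$, so Lemma~\ref{lem:pairs} provides the pairs. There are $n-r=j-1$ other agents, as Lemma~\ref{lem:handout} requires. If line~\ref{line:sweep} allocates, agent $r$ has at least $n-f_r\ge r$ bags that are not short, and Lemma~\ref{lem:rank} gives her at least $4/5$. Every agent who left earlier also received at least $4/5$. Any leftover goods can be assigned arbitrarily.

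By Lemma~\ref{lem:order}, we may assume that the instance is ordered. Set aside the agents with $\MMS_i=0$, namely those with fewer than $n$ goods of positive value. Any other agent is sound whenever her target is at most her original $\MMS_i$. With the targets $\MMS_i$, no agent is named, and we obtain a $4/5$-MMS allocation.

For the computation, start each target at $4/3$ times the agent's least LPT load in the original instance. By Theorem~\ref{thm:lpt}, this lies in $[\MMS_i,\frac43\MMS_i]$. Whenever an agent is named, multiply her target by $1-\varepsilon$ and restart. A named agent has target above $\MMS_i$. So each agent is named $O(1/\varepsilon)$ times, and her target stays at least $(1-\varepsilon)\MMS_i$. The last run gives her at least $\frac45(1-\varepsilon)\MMS_i$.
\end{proof}

\section{Lotteries: three quarters with exact proportionality}
An agent's loads average to her proportional share. Since Lemma~\ref{lem:rank} allows any ranking, we can give her each of these loads with equal probability.

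\begin{theorem}[Simultaneous ex-ante and ex-post guarantees]\label{thm:lottery}
For additive goods, one can compute in polynomial time a uniform lottery over $n$ allocations that is proportional ex ante and $(3n-1)/(4n-2)$-MMS ex post. For additive chores, the same holds with the factor $4/3-1/(3n)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:order}, assume that the instance is ordered. Start from empty bags, and list the goods by nonincreasing value or the chores by nonincreasing cost. Each private schedule is then the agent's own LPT schedule. Apply Lemma~\ref{lem:rank} to the $n$ cyclic shifts of one ranking. In each resulting allocation, every agent does at least as well as with her worst LPT bag, so Theorem~\ref{thm:lpt} gives the ex-post bounds. Each agent takes every rank once, and therefore
\[
\mathbb E[v_i(A_i)]\ge\frac1n\sum_{r=1}^nL_i^m(r)=\frac{v_i(M)}n.\qedhere
\]
\end{proof}

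\section{Shares: three quarters with an incentive to report truthfully}
For a valuation $v$ over goods, let $\ell(v)$ be the least load of LPT on $n$ bags.

\begin{theorem}[The LPT share]\label{thm:share}
The share $\ell$ is feasible, self-maximizing, computable in polynomial time, and at least $(3n-1)/(4n-2)$ times the MMS.
\end{theorem}
\begin{proof}
The proof of Theorem~\ref{thm:lottery} shows feasibility, and Theorem~\ref{thm:lpt} gives the factor. For self-maximization, it suffices to find, for any $v$ and $v'$, a bundle $S$ with $v'(S)\ge\ell(v')$ and $v(S)\le\ell(v)$.

Store the $m$ values and $n$ zeros in registers. LPT can be run with two kinds of operation. A \emph{comparison} replaces the contents of two registers by their maximum and minimum. An \emph{addition} replaces two registers by one holding their sum. If all sorting is done by sorting networks, the sequence of operations does not depend on the valuation. Run it on $v$ and $v'$ in parallel. We claim that, at every stage and for every set $I$ of registers, some bundle $S$ has the following property: $v'(S)$ is at least the sum of $I$ in the run on $v'$, and $v(S)$ is at most the sum of $I$ in the run on $v$.

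Initially, take the goods stored in $I$. After an addition, replace its output, if it lies in $I$, by its two inputs. After a comparison, both sums are unchanged if $I$ contains both outputs or neither. If $I$ contains only the maximum, replace it by the input that is larger in the run on $v'$. If $I$ contains only the minimum, replace it by the input that is smaller in the run on $v$. In each case the sum for $v'$ does not fall and the sum for $v$ does not rise, so the claim follows by induction. At the end, let $I$ consist of the register holding the least load.
\end{proof}

\section{Conclusion}
All three results rest on the fact that greedy schedules computed separately by the agents can be realized together, one rank per agent. Rotating the ranks gives exact proportionality ex ante. Choosing the ranks according to the numbers of short bags, and removing pairs when no ranking works, gives $4/5$ of the maximin share.

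The optimal MMS factor remains unknown. Our analysis needs $\alpha\le4/5$ in an essential place. For a target $\alpha$, the window $W_3$ bounds the goods after position $3n$ by $\alpha/4$, and this keeps them from overfilling a bag only if $\alpha/4\le1-\alpha$. We also do not know whether $4/5$ is compatible with ex-ante proportionality for every $n$, because an agent who leaves through a reduction takes no part in the rotation.

\end{document}
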